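\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}
\newtheorem{fact}{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\unsat}{\mathrm{unsat}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}

\title{Hardness and Approximation Schemes for Throughput Maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Throughput maximization asks for a non-preemptive schedule, on $m$ identical machines, that runs as many of $n$ given jobs as possible between their release times and deadlines. Hyatt-Denesik, Rahgoshay and Salavatipour [ISAAC 2020] gave a $(1-\eps)$-approximation with running time $n^{O(mc^7\eps^{-6})}\log T$, where $c$ is the number of distinct processing times and $T$ is the largest deadline. For unrestricted $c$ the best known ratio is $11/12-\eps$, and the existence of a PTAS has been open.

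We prove that there is no PTAS unless $\mathrm{P}=\mathrm{NP}$, even for one machine and polynomially bounded $T$. The proof rests on a PCP theorem whose constraint graph is a union of constantly many order-preserving matchings. We also give a deterministic $(1-\eps)$-approximation for any number of machines with running time $2^{O_\eps(c\log^4 (2c))}\poly(n,\log T)$. Under the Exponential Time Hypothesis (ETH) the exponent cannot be lowered to $c^{1-\gamma}$ for any $\gamma>0$. Thus there is a PTAS for $c\le \log n/(\log\log n)^4$, and under ETH there is none for $c\le(\log n)^{1+\gamma}$.
\end{abstract}

\section{Introduction}

Scheduling with release times and deadlines is among the oldest topics in combinatorial optimization, and the approximability of some of its basic problems is still unknown. One of these is throughput maximization. The input is a set $J$ of $n$ jobs and a number $m$ of identical machines. Job $j$ has a processing time $p_j$, a release time $r_j$ and a deadline $d_j$. A schedule selects some of the jobs and runs each of them without interruption on one machine between $r_j$ and $d_j$, with no two jobs overlapping on a machine. We want to select as many jobs as possible.

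The problem is strongly NP-hard for $m=1$ \cite{GJ79}, and it stays NP-hard with two distinct processing times \cite{EW14}. Approximation algorithms for it have been studied since the 1990s, but no hardness of approximation was known. Whether it has a polynomial time approximation scheme (PTAS) is raised as an open question in \cite{HRS20,AGTW26}; see also the survey \cite{S12}. We answer this question in the negative. We also determine, up to lower order terms, how many distinct processing times a PTAS can handle.

\subsection{Related Works}

Spieksma \cite{S98} showed that a greedy algorithm has ratio $1/2$, and Bar-Noy et al.\ \cite{BGNS01} obtained $1-1/(1+1/m)^m$ for $m$ machines. Chuzhoy, Ostrovsky and Rabani \cite{COR06} reached $1-1/e-\eps$ by cutting the time line into blocks that hold few jobs each. Im, Li and Moseley \cite{ILM20} improved this to about $0.644$, and also gave ratio $1-O(\sqrt{\log m/m})-\eps$. Three papers from 2026 improve the ratio for general $m$: to $3/4-\eps$ by Armbruster et al.\ \cite{AGTW26}, to $13/17-\eps$ by Tong and Xu \cite{TX26}, and to $11/12-\eps$ by Cherniavskii et al.\ \cite{CKK26}.

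Approximation schemes were known under additional assumptions. Im et al.\ \cite{ILMT15} gave a quasi-polynomial scheme that uses machines of speed $1+\eps$. Without extra speed, Hyatt-Denesik, Rahgoshay and Salavatipour \cite{HRS20} gave a randomized $(1-\eps)$-approximation in time $n^{O(mc^7\eps^{-6})}\log T$ for $c$ distinct processing times. This is a PTAS when both $m$ and $c$ are constant, and it is the starting point of the present paper.

Hardness of approximation was known for two variants. In one, each job comes with an arbitrary list of allowed intervals \cite{S98}. In the other, jobs have different demands for a shared resource \cite{AGHTW25}. Those reductions depend on the extra freedom.

The algorithms of \cite{TX26,CKK26} consider a graph in which a job joins the two blocks at the ends of its time window. The separator argument of \cite{CKK26} handles two nearly crossing-free families of such edges, and its authors note that a third family would need a new argument. Our hard instances are built from a constant number of crossing-free families. Such graphs can be expanders, by the monotone expanders of Bourgain and Yehudayoff \cite{BY13}; see \cite{DW10,DSW16}. For the broader class of graphs of bounded twin-width, Bonnet, Dumas and Duron \cite{BDD26} recently proved conditional hardness of approximating independent set. We do not use their result.

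\subsection{Our Results}

Let $\opt$ be the largest number of jobs that can be scheduled, and let $T$ be the largest deadline. Our main result is the following.

\begin{theorem}\label{thm:hard}
There is an absolute constant $\eps_0>0$ such that, for every fixed $m\ge1$, it is NP-hard to distinguish instances with $\opt=n$ from instances with $\opt\le(1-\eps_0/m)n$. This holds even if $T$ is polynomial in $n$ and all processing times are within a constant factor of each other.
\end{theorem}

So there is no approximation scheme, even in pseudo-polynomial time, unless $\mathrm{P}=\mathrm{NP}$. The gap has to shrink as $m$ grows, by \cite{ILM20}. The constant $\eps_0$ is very small and we do not estimate it. The best possible ratio for one machine, which lies between $11/12$ and $1-\eps_0$, remains open.

Theorem~\ref{thm:hard} shows that the main theorem of \cite{HRS20} cannot be extended to all instances. Our second result improves that theorem: it allows any $m$, and it removes $m$, $c$ and $\eps$ from the exponent of $n$.

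\begin{theorem}\label{thm:alg}
For any number of machines, $c$ distinct processing times and $0<\eps\le1/2$, there is a deterministic $(1-\eps)$-approximation algorithm with running time
\[
2^{O(c\,\eps^{-10}\log^4(c/\eps))}\cdot 2^{\eps^{-O(1/\eps)}}\cdot\poly(n,\log T).
\]
\end{theorem}

The dependence on $c$ is essentially optimal.

\begin{theorem}\label{thm:eth}
Assume ETH. For every $\gamma>0$ there is an $\eps>0$ such that no $(1-\eps)$-approximation algorithm runs in time $2^{O(c^{1-\gamma})}\poly(n,T)$, even for $m=1$.
\end{theorem}

\begin{corollary}\label{cor:threshold}
Instances with $c\le\log n/(\log\log n)^4$ have a PTAS. Under ETH, for every $\gamma>0$, single-machine instances with $c\le(\log n)^{1+\gamma}$ do not.
\end{corollary}

Both lower bounds come from a structured PCP theorem, Theorem~\ref{thm:pcp} below.

\section{Preliminaries}

All input numbers are integers, $p_j\ge1$, and $r_j,d_j\in[0,T]$. We may assume that start times are integers. The \emph{span} of $j$ is $[r_j,d_j)$, and $j$ is \emph{rigid} if $p_j=d_j-r_j$. We write $[t]=\{1,\dots,t\}$, logarithms are to base $2$, and $\poly$ denotes a polynomial of absolute constant degree. ETH implies that 3SAT with $\nu$ clauses cannot be solved in time $2^{o(\nu)}$ \cite{IPZ01}.

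A partial map $f$ between linearly ordered sets is \emph{monotone} if $x<y$ implies $f(x)<f(y)$ for all $x,y\in\dom f$. In particular it is injective. Products of ordered sets are ordered lexicographically.

\begin{definition}[Monotone system]
A monotone system $\Phi$ of degree $D$ and width $k$ consists of
\begin{itemize}
\item a linearly ordered set $V$ of variables, whose labels are bit strings of a common length at most $k$;
\item a list $f_1,\dots,f_D$ of monotone partial maps from $V$ to $V$, where repeated maps and fixed points are allowed;
\item for each $i\in[D]$ and $v\in\dom f_i$, a constraint $(i,v)$, which is a Boolean circuit of size at most $k$ applied to the labels of $v$ and $f_i(v)$.
\end{itemize}
We let $\unsat(\Phi)$ be the least number of constraints violated by a labeling, divided by $D|V|$.
\end{definition}

\begin{theorem}\label{thm:pcp}
There are absolute constants $D$ and $k$ with the following property. For every $\gamma>0$ there are $\delta>0$ and a polynomial time reduction that maps a 3SAT formula with $\nu$ clauses to a monotone system $\Phi$ of degree $D$ and width $k$ with $O(\nu^{1+\gamma})$ variables. If the formula is satisfiable then $\unsat(\Phi)=0$, and otherwise $\unsat(\Phi)\ge\delta$.
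\end{theorem}

\noindent\textbf{Outline:} Section~\ref{sec:hard} derives Theorems~\ref{thm:hard} and~\ref{thm:eth} from Theorem~\ref{thm:pcp}, whose proof is deferred to Section~\ref{sec:pcp}. Section~\ref{sec:alg} proves Theorem~\ref{thm:alg} and can be read on its own.

\section{Proof of Theorems \ref{thm:hard} and \ref{thm:eth}}\label{sec:hard}

We give the reduction for one machine first and then extend it to $m$ machines.

\subsection{Overview of the Reduction}

Each variable gets two intervals of time, called bins, one on each side of a central interval. The way a bin is filled encodes a label. A forbidden pair of labels is represented by a single job that two bins would both need.

The obstacle is that a span is an interval, so a job meant for two bins is also available in all the bins between them. Monotonicity removes this obstacle. The jobs that come from one monotone map have nested spans, and we make the outer jobs slightly longer than the inner ones. A job is then slightly too long to replace the corresponding job of an intermediate bin. Finally, the total processing time equals the length of the time line. Hence a schedule of almost all jobs fills almost all bins almost exactly, and cannot make room for such a replacement.

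\subsection{The Instance}

Let $\Phi$ be a monotone system of constant degree $D$ and constant width, with variables $[N]$ and label set $\Sigma$, where $|\Sigma|\ge2$. Add the identity map $f_0$, and let each constraint $(0,v)$ require its two labels to be equal.

A \emph{class} is a triple $(i,a,b)\in\{0,\dots,D\}\times\Sigma\times\Sigma$. Number the classes by $\kappa\in[s]$, where $s=(D+1)|\Sigma|^2$, and put
\[
\omega_\kappa=4^s+2^\kappa,\qquad C=1+2\sum_{\kappa\in[s]}\omega_\kappa,\qquad M=2sN+1,\qquad U=2CMN .
\]
Every $\omega_\kappa$ is even, and $C$ is an odd constant. Encoding by digits in this way is standard \cite{GJ79}. We need the following property.

\begin{observation}\label{obs:digits}
If a multiset of classes has the same sum of $\omega$-values as a set $S$ of distinct classes, then it equals $S$.
\end{observation}

\begin{proof}
Let the multiset have $t$ elements. Since $\sum_{\kappa\in S}2^\kappa<4^s$, we have $t\le|S|\le s$. So its terms $2^\kappa$ add up to at most $s2^s<4^s$. It follows that $t=|S|$ and that these terms add up to $\sum_{\kappa\in S}2^\kappa$. If two terms were equal, repeated merging of equal terms would give a binary representation of this number with fewer than $|S|$ ones. Hence the terms are distinct, and they are those of $S$.
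\end{proof}

From left to right, the time line contains the intervals
\[
L_N,\ \dots,\ L_2,\ L_1,\ G,\ R_1,\ R_2,\ \dots,\ R_N .
\]
The intervals $L_v$ and $R_v$ are the \emph{bins of index $v$} and have length $UC+Mv$. The length of $G$ is fixed below. There are three kinds of jobs.

\begin{itemize}
\item \emph{Separators.} There is a gap of length $U$ between any two consecutive intervals and at both ends. Each gap is the span of one rigid job.

\item \emph{Conflict jobs.} For every constraint $(i,v)$, including those with $i=0$, and every pair $(a,b)$ that violates it, there is one job. Its class is $\kappa=(i,a,b)$ and its processing time is $U\omega_\kappa+v+f_i(v)$. Its span is the smallest interval containing $L_v$ and $R_{f_i(v)}$. We say that it is \emph{demanded} by $(L_v,a)$ and by $(R_{f_i(v)},b)$.

\item \emph{Selectors.} For a bin $B$ and a label $a$, let $S(B,a)$ be the set of jobs demanded by $(B,a)$. The selector $(B,a)$ has processing time $|B|-\sum_{j\in S(B,a)}p_j$. Its span is the smallest interval containing $B$ and $G$.
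\end{itemize}

Call $\lfloor p_j/U\rfloor$ the \emph{coarse part} of $j$ and $p_j\bmod U$ its \emph{fine part}. The jobs of $S(B,a)$ have distinct classes, because each $f_i$ is injective. Their fine parts therefore add up to at most $2sN<M$. This gives the following properties.
\begin{itemize}
\item A conflict job has an even coarse part.
\item A selector of a bin of index $v$ has an odd coarse part larger than $C/2$, and a fine part in $(M(v-1),Mv]$.
\item All fine parts are at most $MN$, and all processing times lie in $[U,(C+1)U]$.
\end{itemize}

Choose $|G|$ so that the total processing time of all jobs equals the length $T$ of the time line. This length $|G|$ is positive, since each bin has at least two selectors and each is longer than half the bin. The instance has $n=\Theta(N)$ jobs, and $T=O(N^3)$.

\begin{lemma}\label{lem:complete}
If $\unsat(\Phi)=0$ then all jobs can be scheduled.
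\end{lemma}

\begin{proof}
Take a satisfying labeling, and give both bins of index $v$ the label of $v$. In a bin $B$ with label $a$, run the selector $(B,a)$ and the jobs of $S(B,a)$. They fill $B$ exactly. No job is used twice, since that would mean a violated constraint. Run all the separators. The remaining jobs have total length $|G|$, and their spans contain $G$, so we run them there.
\end{proof}

\subsection{Structure of a Near Optimum Solution}

Fix a schedule. A bin is \emph{good} if both adjacent separators are scheduled and the machine is idle for less than $U/2$ time in the bin.

\begin{lemma}\label{lem:good}
For every good bin $B$ there is a label $a$ such that the jobs run in $B$ are exactly the selector $(B,a)$ and the jobs of $S(B,a)$.
\end{lemma}

\begin{proof}
Let $B$ have index $v$. Because of the separators, every job that runs during $B$ lies inside $B$. Since $|B|<(C+1)U$, the coarse parts of these jobs add up to at most $C$. So there are at most $C$ jobs, and their fine parts add up to at most $CMN=U/2$. If the coarse parts added up to at most $C-1$, the idle time would be at least $U/2$. Hence they add up to exactly $C$, and the fine parts add up to at most $Mv$.

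As $C$ is odd, $B$ contains a selector. It contains only one, since two coarse parts of selectors add up to more than $C$. The span of this selector meets $B$, so it belongs to a bin on the same side of $G$, of some index $v'\ge v$. Its fine part is more than $M(v'-1)$ and at most $Mv$, so $v'=v$. Thus it is the selector $(B,a)$ for some label $a$.

The other jobs in $B$ are conflict jobs whose coarse parts have the same sum as those of $S(B,a)$. By Observation~\ref{obs:digits}, there is exactly one job $j'$ in $B$ for each $j\in S(B,a)$, and it has the class of $j$. Say that $j$ comes from constraint $(i,w)$ and $j'$ from constraint $(i,w')$. If $B$ is a left bin, then $v=w$, and $w'\ge w$ because the span of $j'$ meets $B$. If $B$ is a right bin, then $v=f_i(w)$ and $f_i(w')\ge f_i(w)$, so again $w'\ge w$. By monotonicity,
\[
p_{j'}-p_j=(w'-w)+(f_i(w')-f_i(w))\ge0,
\]
with equality only if $j'=j$. The selector leaves exactly $\sum_{j\in S(B,a)}p_j$ time in $B$. Therefore $j'=j$ for every $j$.
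\end{proof}

\begin{lemma}\label{lem:sound}
Every schedule omits at least $\unsat(\Phi)\cdot N/(4(C+2))$ jobs.
\end{lemma}

\begin{proof}
Suppose $t$ jobs are omitted. The total idle time equals their total length, which is at most $t(C+1)U$. So at most $2t+2(C+1)t=2(C+2)t$ bins are not good. Label each good bin as in Lemma~\ref{lem:good}. Give variable $v$ the label of $L_v$ if that bin is good, and any label otherwise.

Consider a constraint $(i,v)$ with $i\ge1$, let $w=f_i(v)$, and suppose that $L_v$, $L_w$ and $R_w$ are good. No conflict job runs in two bins. Hence the labels of $L_w$ and $R_w$ are equal, and the labels of $L_v$ and $R_w$ satisfy $(i,v)$. So our labeling satisfies $(i,v)$. Each bin plays one of these three roles for at most $2D$ constraints. Thus $\unsat(\Phi)\cdot DN\le 2D\cdot2(C+2)t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard} for $m=1$]
Apply Theorem~\ref{thm:pcp} with $\gamma=1$, followed by Lemmas~\ref{lem:complete} and~\ref{lem:sound}, and recall that $n=\Theta(N)$.
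\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eth}]
We may assume $\gamma<1$. Theorem~\ref{thm:pcp} and our reduction give instances with $c\le n=O(\nu^{1+\gamma})$ and a constant gap that depends only on $\gamma$. For $\eps$ below this gap, an algorithm as in the statement would solve 3SAT in time $2^{O(\nu^{1-\gamma^2})}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
The first claim is immediate from Theorem~\ref{thm:alg}. For the second, pad any instance until it has at least $2^{c^{1/(1+\gamma)}}$ jobs, using jobs that have an existing processing time and an empty span. A PTAS for the padded instances would contradict Theorem~\ref{thm:eth}.
\end{proof}

\subsection{Extension to $m$ Machines}

Cover $[0,T)$ by $\lceil T/U\rceil\le(C+1)n$ consecutive segments of length $U$. For each segment add $m-1$ rigid jobs, called \emph{fillers}, with that segment as their span. The new instance has $O(mn)$ jobs. If all original jobs fit on one machine, then all jobs fit on $m$ machines.

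Conversely, take an $m$-machine schedule that omits $t$ jobs. Consider a segment with $x\ge1$ omitted fillers. At most $x+1$ original jobs run at any moment of it. An original job that meets the segment has length at least $U$, so it runs during the first or the last unit of the segment. Hence at most $2(x+1)\le4x$ original jobs meet the segment. Delete these jobs, for every such segment. The remaining original jobs are pairwise disjoint in time, so they form a one-machine schedule that omits at most $4t$ jobs. For an unsatisfiable formula, Lemma~\ref{lem:sound} gives $t=\Omega(n)$. This completes the proof of Theorem~\ref{thm:hard}.

\section{Monotone Systems: Proof of Theorem \ref{thm:pcp}}\label{sec:pcp}

We start from a monotone system with long labels, which is easy to obtain, and shorten the labels three times. Ordinary proof composition \cite{AS98} also shortens labels, but it replaces a label by a table whose entries are queried in an arbitrary pattern. This destroys monotonicity. To restore it, we store the table as a polynomial on an integer box and read entry $u$ along a line in direction $u$. A query is then a translation of the box, which is monotone. Reading a polynomial along lines is a standard device from algebraic PCPs \cite{ALMSS98}; here it also serves to preserve the order.

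We use four known results.

\begin{fact}[Monotone expanders \cite{BY13}; see also \cite{DW10}]\label{fact:exp}
There are constants $D_0$ and $0<\beta\le1$ such that, for every $t$, one can construct in time $\poly(t)$ monotone partial maps $g_1,\dots,g_{D_0}$ from $[t]$ to $[t]$ with $|\bigcup_l g_l(A)\setminus A|\ge\beta|A|$ whenever $|A|\le t/2$.
\end{fact}

The finitely many small values of $t$ are covered by the shifts by $\pm1$. We use Fact~\ref{fact:exp} in the following form, obtained by applying it to each level set other than a largest one.
\begin{quote}
$(*)$ If a function $x$ on $[t]$ differs from a most frequent value at $W$ points, then there are at least $\beta W$ pairs $(l,i)$ with $i\in\dom g_l$ and $x(i)\ne x(g_l(i))$.
\end{quote}

\begin{fact}[Assignment testers \cite{BGHSV06,DR06,Din07}]\label{fact:tester}
For every $\eta>0$ there are constants $q$ and $\rho>0$ and a polynomial time algorithm that maps a Boolean circuit to a list of tests. Each test reads at most $q$ bits, taken from the input of the circuit and from a set of auxiliary bits. If the circuit accepts an input, then some setting of the auxiliary bits passes all tests. If an input differs from every accepted input in at least an $\eta$ fraction of the positions, then every setting fails at least a $\rho$ fraction of the tests.
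\end{fact}

\begin{fact}[Quasi-linear PCPs \cite{BS08,Din07}]\label{fact:short}
There is a polynomial time reduction from 3SAT with $\nu$ clauses to binary constraint satisfaction over a constant alphabet, on a graph with $\nu(\log\nu)^{O(1)}$ vertices, bounded degree and no isolated vertices. Satisfiable formulas give satisfiable instances. For unsatisfiable formulas, every assignment violates a constant fraction of the edges.
\end{fact}

\begin{fact}[Bene\v{s} routing \cite{Ben65}]\label{fact:benes}
Every permutation of $[s]^r$ is a composition of $2r-1$ permutations, each of which changes only one coordinate. These can be found in time $\poly(s^r)$.
\end{fact}

Call a transformation of monotone systems \emph{gap-preserving} if it maps satisfiable systems to satisfiable systems and decreases $\unsat$ by at most an absolute constant factor. All transformations below take time polynomial in the sizes of their input and output.

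\subsection{A System with Long Labels}

Routing constraints through a fixed network is a familiar step in PCP constructions \cite{PS94,DM11}. Here it is needed only for the near-linear size in Theorem~\ref{thm:pcp}.

\begin{lemma}\label{lem:start}
For every fixed $r\ge1$ there is a polynomial time reduction from 3SAT to monotone systems with $s^r=O_r(\nu(\log\nu)^{O(1)})$ variables, where the degree and the width are $O_r(s)$. Satisfiable formulas give $\unsat=0$, and unsatisfiable ones give $\unsat=\Omega_r(1)$.
\end{lemma}

\begin{proof}
Let the graph of Fact~\ref{fact:short} have $N_0$ vertices. Put $s=\lceil N_0^{1/r}\rceil$ and regard the vertices as points of $V=[s]^r$, so $|V|\le2^rN_0$. Split the edges into $O(1)$ matchings, extend each matching to an involution of $V$, and apply Fact~\ref{fact:benes}. Every edge now has a \emph{route} $z_0,\dots,z_{2r-1}$ from one endpoint to the other, in which consecutive points lie on a common axis-parallel line. Each point occurs $O(r)$ times in routes.

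Each point owns one register for its own value and one for each of its occurrences in a route. A register holds a symbol of the constant alphabet. The label of $z$ lists contents for all registers owned by points on the $r$ axis-parallel lines through $z$. The \emph{local check} at $z$ examines this label for each occurrence $z=z_t$ in a route:
\begin{itemize}
\item if $t=0$, the first register of the route must hold the value of $z$;
\item if $t<2r-1$, registers $t$ and $t+1$ of the route must be equal;
\item if $t=2r-1$, the last register and the value of $z$ must satisfy the edge.
\end{itemize}
For each coordinate, and each integer $\sigma$ with $|\sigma|<s$, take the monotone partial map that adds $\sigma$ to that coordinate. Its constraint at $z$ requires that the local check at $z$ passes, and that the two labels agree on all registers of their common line in this direction. The degree is $r(2s-1)$ and the width is $O_r(s)$. A satisfying assignment of the graph gives a satisfying labeling.

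Now take any labeling. Call $z$ \emph{bad} if at least $s/2$ of the constraints $(i,z)$ are violated. A point that is not bad passes its local check. Two such points on a common line agree on its registers, because both agree with some point of that line. Give each vertex the value that its own label claims for it. This assignment satisfies every edge whose route has no bad point. So for an unsatisfiable formula there are $\Omega(N_0/r)$ bad points and $\Omega(sN_0/r)$ violated constraints. Dividing by $r(2s-1)|V|$ proves the lemma.
\end{proof}

\subsection{Reducing the Degree}

The next lemma is the expander replacement of \cite{PY91}, ordered as in the monotone replacement product of \cite{DW10}.

\begin{lemma}\label{lem:degree}
There is a gap-preserving transformation from systems with variables $V$, degree $D$ and width $k$ to systems with $D|V|$ variables, degree $D_0+1$ and width $O(k)$.
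\end{lemma}

\begin{proof}
The new variables are $[D]\times V$. The monotone map $(i,v)\mapsto(i,f_i(v))$ carries the old constraint $(i,v)$. The $D_0$ monotone maps $(i,v)\mapsto(g_l(i),v)$, from Fact~\ref{fact:exp} with $t=D$, carry equality constraints. Copying labels shows that satisfiability is preserved.

Suppose a labeling of the new system violates $N_1$ old constraints and $N_2$ equalities. Give each $v$ a most frequent label among its $D$ copies, and let $W$ be the total number of copies with a different label. By $(*)$, $\beta W\le N_2$. Each copy takes part in at most two old constraints. Therefore $\unsat(\Phi)\cdot D|V|\le N_1+2W\le(2/\beta)(N_1+N_2)$.
\end{proof}

\subsection{Reducing the Width}

\begin{lemma}\label{lem:width}
Let $\Phi$ have variables $V$, degree $D=D_0+1$ and width $k\ge2$. There is a number $M=k^{O(1)}$ such that, for all positive integers $h,d$ with $\binom{h+d-1}{d}\ge M$, there is a gap-preserving transformation of $\Phi$ to a system with at most $|V|\cdot k^{O(1)}(2hd)^{O(h)}$ variables, degree $O(d)$ and width $(2d)^{O(1)}$.
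\end{lemma}

\begin{proof}
\emph{Step 1: tables of bits.} Encode labels by an explicit binary linear code of length $O(k)$ and constant relative distance. For each constraint $(i,v)$, consider the circuit that accepts exactly the pairs of codewords whose labels satisfy $(i,v)$. Apply Fact~\ref{fact:tester} to it, with $\eta$ equal to a quarter of the relative distance. The \emph{table} of $v$ has room for one codeword and for the auxiliary bits of the constraints $(1,v),\dots,(D,v)$. Pad all tables to a common size $M=k^{O(1)}$.

Repeat each list of tests cyclically until all lists have the same length $R=k^{O(1)}$. This reduces $\rho$ by at most a factor $2$. Put $E=DR$. Tests are now indexed by pairs $(e,v)$, where $e\in[E]$ specifies an index $i$ and a position in a list. Test $(e,v)$ exists when $v\in\dom f_i$. By adding dummy queries, we may assume that it reads $q$ bits from the table of $v$ and then $q$ bits from the table of $f_i(v)$. So for $\sigma\in[2q]$, its $\sigma$-th bit is at some position $u_{e,v,\sigma}$ in the table of $\phi_{e,\sigma}(v)$, where $\phi_{e,\sigma}$ is the identity or $f_i$.

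If $\Phi$ is satisfiable, some filling of the tables passes all tests. Given any filling, decode each table to the label with the nearest codeword. If the decoded labels violate $(i,v)$, then the input of its circuit is $\eta$-far from every accepted input. Hence
\begin{equation}\label{eq:tables}
\text{every filling fails at least }\ \tfrac{\rho}{2}\,\unsat(\Phi)\,E|V|\ \text{ tests.}
\end{equation}

\emph{Step 2: polynomials.} Identify the $M$ table positions with distinct points of
\[
\cU=\{u\in\mathbb{Z}_{\ge0}^h:\ u_1+\dots+u_h=d\},\qquad |\cU|=\tbinom{h+d-1}{d}.
\]
Choose a prime $p$ with $2d\le p\le4d$. For $u\in\cU$, the polynomial
\[
\prod_{a=1}^{h}\ \prod_{b=0}^{u_a-1}\frac{z_a-b\,(z_1+\dots+z_h)/d}{u_a-b}
\]
over $\F_p$ is homogeneous of degree $d$. It is $1$ at $u$. It is $0$ at every other $z\in\cU$, since $z_a<u_a$ for some $a$. So every table extends to a homogeneous polynomial $P$ of degree $d$. For every $x$, the coefficient of $\tau^d$ in $P(x+\tau u)$ is $P(u)$. We call the coefficient of $\tau^d$ the \emph{top coefficient}.

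\emph{Step 3: the new system.} Define the boxes
\[
X=\{0,\dots,hpd-1\}^h,\qquad Z=\{0,\dots,(h+1)pd-1\}^h .
\]
Then $|Z|\le3|X|$. Also $x+\tau u\in Z$, with addition over the integers, for all $x\in X$, $u\in\cU$ and $\tau\in\{0,\dots,p-1\}$.

The variables are $[E]\times V\times Z$. A label consists of an element $\alpha\in\F_p$ and $2q$ univariate polynomials $Q_1,\dots,Q_{2q}$ of degree at most $d$. Field elements are stored as bit strings and read modulo $p$. There are two kinds of constraints.
\begin{itemize}
\item \emph{Line constraints.} For each $\sigma\in[2q]$ and $\tau\in\{0,\dots,p-1\}$, take the map
\[
(e,v,x)\ \mapsto\ \bigl(e,\ \phi_{e,\sigma}(v),\ x+\tau u_{e,v,\sigma}\bigr),
\]
defined when test $(e,v)$ exists and $x\in X$. The constraint requires that the top coefficients of $Q_1,\dots,Q_{2q}$ in the first label are bits that pass test $(e,v)$, and that $Q_\sigma(\tau)$ equals the element $\alpha$ of the second label.

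\item \emph{Copy constraints.} Take the maps $(e,v,z)\mapsto(g_l(e),v,z)$, from Fact~\ref{fact:exp} with $t=E$, and list each of them $p$ times. The constraint requires the two elements $\alpha$ to be equal.
\end{itemize}
The maps of the second kind are clearly monotone. A map of the first kind fixes $e$, is monotone in $v$ for fixed $e$, and is a translation in $x$ for fixed $(e,v)$. So it is monotone too. The degree is $(2q+D_0)p$, and the size and width are as claimed.

\emph{Step 4: completeness.} Take tables that pass all tests, and extend the table of $v$ to a polynomial $P_v$. At $(e,v,z)$ put $\alpha=P_v(z)$. If test $(e,v)$ exists, also put $Q_\sigma(\tau)=P_{\phi_{e,\sigma}(v)}(z+\tau u_{e,v,\sigma})$. All constraints are satisfied.

\emph{Step 5: soundness.} Suppose a labeling violates $N_1$ line constraints and $N_2$ copy constraints. Let $A(v,z)$ be a most frequent value of $\alpha$ among the variables $(e,v,z)$, $e\in[E]$. Call a variable \emph{deviant} if its $\alpha$ differs from this value, and let $W$ be the number of deviant variables. By $(*)$, $p\beta W\le N_2$.

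For $x\in X$, $w\in V$ and $u\in\cU$, fix a polynomial $Q^*_{x,w,u}$ of degree at most $d$ that agrees with $\tau\mapsto A(w,x+\tau u)$ at as many $\tau\in\{0,\dots,p-1\}$ as possible. Two distinct polynomials of degree at most $d$ differ at $p-d$ or more points. So every other such polynomial disagrees with this function at $(p-d)/2\ge p/4$ or more points.

Each $x\in X$ defines a filling of the tables. Position $u$ of table $w$ gets the top coefficient of $Q^*_{x,w,u}$ if this is a bit, and gets $0$ otherwise. Suppose this filling fails test $(e,v)$, and consider the label of $(e,v,x)$. There are two cases.
\begin{itemize}
\item Its top coefficients are not bits that pass the test. Then all line constraints from $(e,v,x)$ are violated.
\item They are such bits. Then $Q_\sigma\ne Q^*_{x,w,u}$ for some $\sigma$, where $w=\phi_{e,\sigma}(v)$ and $u=u_{e,v,\sigma}$. Hence $Q_\sigma(\tau)\ne A(w,x+\tau u)$ for at least $p/4$ values of $\tau$.
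\end{itemize}
In both cases, at least $p/4$ line constraints from $(e,v,x)$ are violated or end at a deviant variable. At most $2qp$ line constraints end at any one variable. Applying \eqref{eq:tables} for every $x\in X$ gives
\[
\frac p4\cdot\frac\rho2\,\unsat(\Phi)\,E|V||X|\ \le\ N_1+2qpW\ \le\ \frac{2q}{\beta}\,(N_1+N_2).
\]
The degree of the new system times its number of variables is at most $3(2q+D_0)\,pE|V||X|$. So the transformation is gap-preserving.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pcp}]
We use Lemma~\ref{lem:width} with two choices of parameters, and may assume $M\ge16$.
\begin{enumerate}
\item[(I)] Let $d=\lceil\log M\rceil^2$ and $h=1+\lceil\log M/\log\log M\rceil$. Then
\[
\binom{h+d-1}{d}\ge\Bigl(\frac d{h-1}\Bigr)^{h-1}\ge(\log M)^{h-1}\ge M .
\]
The number of variables grows by a factor $k^{O(1)}$, and the new width is $(\log k)^{O(1)}$.
\item[(II)] Let $d=1$ and $h=M$. The number of variables grows by a factor $2^{k^{O(1)}}$, and the new width is an absolute constant.
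\end{enumerate}
Start with Lemma~\ref{lem:start}, apply (I) twice, and apply (II) once. After each of these four steps apply Lemma~\ref{lem:degree}. The width goes from $O_r(s)$ to $(\log s)^{O(1)}$, then to $(\log\log s)^{O(1)}$, and then to an absolute constant. The final degree is $D_0+1$.

Step (II) costs a factor $2^{(\log\log s)^{O(1)}}=s^{o(1)}$. So the final number of variables is $O_r(s^{r+O(1)})$, where the $O(1)$ in the exponent is absolute. For a large enough constant $r$ this is $O(\nu^{1+\gamma})$. We made a constant number of gap-preserving transformations, so the gap is still $\Omega_r(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:alg}}\label{sec:alg}

We assume that $1/\eps\ge2$ is an integer, $\opt\ge1$ and $m\le n$. We obtain ratio $1-O(\eps)$, which suffices after rescaling $\eps$. We first treat $m\le\eps^{-3}$; Section~\ref{sec:many} handles larger $m$.

\subsection{Overview of the Algorithm}

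We cut the time line into blocks that hold few jobs each, and build a binary tree over the blocks. We then shrink the spans so that each node of the tree has few types of jobs. This plays the role of the head and tail cutting of \cite{HRS20}, but it uses geometric grouping \cite{KK82} by rank, and its loss does not grow with $c$.

Next we discard a band of levels of the tree, in the spirit of the blocks and superblocks of \cite{AGTW26}. The subtrees below the band have depth $O_\eps(\log 2c)$, and we solve them by dynamic programming. The jobs above the band have so few distinct endpoints that a linear program can distribute them with almost no rounding loss.

\subsection{Structure of a Near Optimum Solution}

Put $K=4(m/\eps)^{1/\eps+1}$. Given a partition of the time line into intervals, called \emph{blocks}, a schedule is \emph{canonical} if every job runs inside one block and every block contains at most $K$ jobs. The next lemma is a version of the decomposition of Chuzhoy, Ostrovsky and Rabani \cite{COR06}. We include a proof for our parameters.

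\begin{lemma}\label{lem:blocks}
In polynomial time one can compute $1/\eps$ partitions of $[0,T)$, each with at most $2\opt$ blocks, such that one of them has a canonical schedule of at least $(1-7\eps)\opt$ jobs.
\end{lemma}

\begin{proof}
The greedy algorithm on an interval uses one machine, and repeatedly appends the unused job that can finish earliest within its span and the interval. Suppose it does not use an available job $j$ that could run during $[a,b)$ inside the interval. Then some greedy completion time lies in $(a,b]$. To see this, consider the last greedy completion time that is at most $a$, or the start of the interval if there is none. At that moment $j$ could finish by time $b$, so the next greedy job does.

Let $k_i=(m/\eps)^i$, $S_0=J$ and $\Pi_0=\{[0,T)\}$. For $i=1,\dots,1/\eps+1$ we build a set $S_i\subseteq S_{i-1}$ and a refinement $\Pi_i$ of $\Pi_{i-1}$. Go through the blocks of $\Pi_{i-1}$. In each block run the greedy algorithm on the jobs of $S_{i-1}$ that are not yet in $S_i$. If it schedules at least $k_i$ jobs, \emph{accept} the block: add those jobs to $S_i$, and cut the block at every $k_i$-th completion time. Otherwise do nothing.

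Each $S_i$ with $i\ge1$ can be scheduled, so $|S_i|\le\opt$. Round $i$ therefore accepts at most $\opt/k_i$ blocks and makes at most $\opt/k_i$ cuts. In total there are at most $2\eps\,\opt/m\le\opt$ cuts.

Any schedule runs at most $2mk_i$ jobs of $S_{i-1}\setminus S_i$ inside one block of $\Pi_i$. Indeed, at most $mk_i$ of them were unused by the greedy run on that part of the time line, by the first paragraph. Fewer than $k_i$ were used by a run that was not accepted. Summing over the rounds, any schedule runs at most $4mk_i$ jobs of $J\setminus S_i$ inside one block of $\Pi_i$.

Some $i\in\{2,\dots,1/\eps+1\}$ has $|S_{i-1}|-|S_i|\le\eps\,\opt$. Take an optimum schedule and delete from it
\begin{itemize}
\item the jobs that cross a cut of $\Pi_i$, of which there are at most $2\eps\,\opt$;
\item the jobs of $S_{i-1}$;
\item the remaining jobs in the blocks accepted in round $i$, of which there are at most $(\opt/k_i)\cdot4mk_{i-1}=4\eps\,\opt$.
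\end{itemize}
Then insert the accepted greedy schedules of round $i$. The result has at least $(1-7\eps)\opt$ jobs. Each block of $\Pi_i$ contains at most $\max\{k_i,4mk_{i-1}\}\le K$ of them.
\end{proof}

The algorithm tries all these partitions, and we analyze the right one. Append dummy blocks after $T$ so that the number $B\le4\opt$ of blocks is a power of two. Build a complete binary tree whose leaves are the blocks, and identify each node with the union of its blocks. Attach each job to the lowest node that contains its span. The \emph{height} of the job is the height of this node.

A \emph{family} is the set of all jobs with a given processing time that are attached to a given node of height $\ell\ge1$. Let $t$ be the boundary between the two children of that node. Every job of the family has $r_j<t<d_j$. A canonical schedule uses at most $K2^\ell$ of these jobs, and runs each entirely to the left or entirely to the right of $t$.

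We round the spans in each family $F$ as follows. Rank the jobs $1,\dots,|F|$ from the latest deadline to the earliest, breaking ties arbitrarily. For a rank $\rho$, let $\rho^+$ be the least number of the form $\lfloor(1+\eps)^i\rfloor$ that is at least $\rho$. Then $\rho\le\rho^+\le(1+\eps)\rho$. If $\rho\le K2^\ell$, the job of rank $\rho$ receives the original deadline of the job of rank $\min\{\rho^+,|F|\}$. Otherwise it receives deadline $t$. Release times are rounded symmetrically, ranking from the earliest to the latest.

Spans only shrink, and we keep each job attached to its original node. The family now has
\[
g_\ell=O\bigl(\eps^{-1}\log(K2^\ell)\bigr)
\]
distinct release times and deadlines. Jobs of one family with the same rounded span are interchangeable, and form a \emph{type}.

\begin{lemma}\label{lem:round}
The rounded instance has a canonical schedule of at least $(1-9\eps)\opt$ jobs.
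\end{lemma}

\begin{proof}
Take the schedule of Lemma~\ref{lem:blocks}. We treat each family separately, and only reuse execution intervals of its own jobs. Suppose $k\le K2^\ell$ jobs of the family are scheduled.

If a job to the right of $t$ has deadline rank above $k$, then some job of deadline rank at most $k$ is unscheduled. That job has the same length, is released before $t$, and has a deadline at least as late, so it can take over the interval. After such exchanges on both sides, all jobs on the right have deadline rank at most $k$, and all jobs on the left have release rank at most $k$.

Let $j_1,\dots,j_s$ be the jobs on the right, with ranks $\rho_1<\dots<\rho_s\le k$, and put $w=\lfloor\eps k\rfloor$. For $i\le s-w$ we have $\rho_i^+\le\rho_i+w\le\rho_{i+w}$. So the rounded deadline of $j_i$ is no earlier than the original deadline of $j_{i+w}$, and its rounded release time is at most $t$. Move each such $j_i$ to the interval of $j_{i+w}$, and drop the other jobs on the right. Do the same on the left. At most $2\eps k$ jobs are lost.
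\end{proof}

Let $\Delta=\lceil C_0\log(cK/\eps)\rceil$ for a large absolute constant $C_0$. For some $\ell\in\{0,\Delta,\dots,(1/\eps-1)\Delta\}$, at most $\eps\,\opt$ jobs in the schedule of Lemma~\ref{lem:round} have height in $(\ell,\ell+\Delta]$. We try all these values of $\ell$, and delete all jobs with heights in this band. The remaining jobs are \emph{low} if their height is at most $\ell$, and \emph{high} otherwise.

The nodes of height $\ell$ are called \emph{pieces}. If the tree has height less than $\ell$, the root is the only piece. A canonical schedule runs at most $Q=K2^\ell$ jobs in a piece.

Let $Y$ be the number of distinct endpoints of the rounded spans of high jobs. Then
\[
Y\le\sum_{h>\ell+\Delta}\frac B{2^h}\cdot 2c\,g_h
=O\Bigl(\frac{cB\,(\ell+\Delta+\log K)}{\eps\,2^{\ell+\Delta}}\Bigr).
\]
Since $B\le4\opt$ and $\ell+\Delta\le\Delta/\eps$, a large enough $C_0$ gives
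\begin{equation}\label{eq:few}
cYQ=O\Bigl(\frac{c^2K\,(\Delta/\eps+\log K)}{\eps\,2^\Delta}\Bigr)\cdot\opt\ \le\ \eps\,\opt .
\end{equation}

Discard each piece that has one of the $Y$ endpoints in its interior. This loses at most $YQ\le\eps\,\opt$ jobs. So the remaining pieces have a canonical schedule of at least $(1-11\eps)\opt$ low and high jobs.

The endpoints cut the time line into at most $Y+1$ \emph{chunks}. Every remaining piece lies in one chunk. The rounded span of a high job contains a chunk or is disjoint from it.

\subsection{Finding a Near Optimum Canonical Solution}

Let $\pi_1,\dots,\pi_c$ be the distinct processing times. Consider a piece $P$ and a vector $u\in\{0,\dots,Q\}^c$. Create $u_\sigma$ \emph{placeholder} jobs of length $\pi_\sigma$ and span $P$, for each $\sigma$. Let $\val(P,u)$ be the largest total number of jobs in a canonical schedule inside $P$ that consists of all the placeholders and some low jobs. We ignore pairs $(P,u)$ for which no such schedule exists.

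\begin{lemma}\label{lem:dp}
All values $\val(P,u)$, with corresponding schedules, can be computed in time
\[
2^{O(c\eps^{-2}\log^4Q)}\cdot2^{O(K)}\cdot\poly(n,\log T).
\]
\end{lemma}

\begin{proof}
We process the blocks of $P$ from left to right. A state records how many placeholders of each length have been used. It also records how many jobs of each type have been used, for the types attached to those ancestors of the current block that have height between $1$ and $\ell$. For each state we store the largest number of jobs scheduled so far. The counters of a node start at zero at its first block and are forgotten after its last block. There are at most $c(1+\ell g_\ell^2)=O(c\eps^{-2}\log^3Q)$ counters, each at most $Q$.

A transition chooses how many placeholders of each length and how many jobs of each type run in the next block, within the available supply. These jobs are mandatory. It then adds as many jobs of height $0$ attached to this block as possible, with at most $K$ jobs in total. Such jobs cannot be used in any other block, so the recurrence is exact.

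It remains to test whether the mandatory jobs and some $t$ jobs of height $0$ fit in the block. We use color coding \cite{AYZ95}, which \cite{AGTW26} also apply inside blocks. One can construct $2^{O(t)}\log n$ colorings with $t$ colors such that every set of $t$ jobs gets distinct colors in one of them. Give each mandatory job an extra color of its own. For every set of colors, compute the earliest time at which one machine can finish one job of each of these colors inside the block, by recursion on the last job. Then test, by a second recursion over subsets, whether the set of all colors splits into at most $m$ feasible sets. This takes time $2^{O(K)}\poly(n,\log T)$.
\end{proof}

If $Y=0$ there are no high jobs, and we output the schedules for $u=0$. Otherwise we solve the following linear program. It has a variable $z_{P,u}\ge0$ for each remaining piece $P$ and feasible vector $u$. It has a variable $y_{j,H}\ge0$ for each high job $j$ and each chunk $H$ contained in its rounded span.
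\begin{align*}
\text{maximize}\quad&\sum_{P,u}\val(P,u)\,z_{P,u}\\
\text{subject to}\quad&\sum_u z_{P,u}=1&&\text{for each remaining piece }P,\\
&\sum_{P\subseteq H}\sum_u u_\sigma z_{P,u}\le\sum_{j:\,p_j=\pi_\sigma}y_{j,H}&&\text{for each chunk $H$ and }\sigma\in[c],\\
&\sum_H y_{j,H}\le1&&\text{for each high job }j.
\end{align*}
The canonical schedule above shows that the optimum is at least $(1-11\eps)\opt$.

Fix $y$ as in an optimal solution, and find an optimal vertex $z$ of the resulting program. This program has one equation per piece and at most $c(Y+1)\le2cY$ further constraints. Every piece has a positive variable, so at most $2cY$ pieces have more than one. Leave those pieces empty. By \eqref{eq:few}, this loses at most $2cYQ\le2\eps\,\opt$.

Each other piece has chosen a single vector $u$, and we use its schedule. For each chunk and each length, the number of placeholders is an integer that is covered by the fractional assignment $y$. By the integrality of bipartite $b$-matching, we can replace all placeholders by distinct high jobs of the same lengths whose spans contain the respective chunks. The result is a feasible schedule of at least $(1-13\eps)\opt$ jobs.

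The linear program has size $(Q+1)^{O(c)}\poly(n)$. Since $m\le\eps^{-3}$, we have $K=\eps^{-O(1/\eps)}$ and
\[
\log Q\le\log K+\Delta/\eps=O(\eps^{-2}\log(c/\eps)).
\]
With Lemma~\ref{lem:dp}, this gives the running time in Theorem~\ref{thm:alg}.

\subsection{Extension to Any Number of Machines}\label{sec:many}

For $m>\eps^{-3}$, Im, Li and Moseley \cite{ILM20} already achieve ratio $1-O(\eps)$ by rounding a linear program. We give a short version of that approach which is deterministic and runs in time $\poly(n,\log T,1/\eps)$.

A \emph{run} $R$ is a one-machine schedule with between $1$ and $n$ executions, in which a job may be executed more than once. Let $|R|$ be the number of executions, and let $n_j(R)$ be the number of executions of $j$. The packing program
\[
\max\Bigl\{\sum_R|R|\,x_R\ :\ \sum_Rx_R\le m,\quad\sum_Rn_j(R)\,x_R\le1\ \ (j\in J),\quad x\ge0\Bigr\}
\]
has value at least $\opt$. The method of Garg and K\"onemann \cite{GK07} finds a $(1-O(\eps))$-approximate solution with polynomial support. It needs an oracle that, for positive prices $y$, minimizes $(y_0+\sum_jn_j(R)y_j)/|R|$ within a factor $1+\eps$.

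For the oracle, guess the largest price $y^*$ of a job in $R$. Ignore the jobs with higher prices, and round the other job prices up to multiples of $\eps y^*/n$. For each number of executions and each rounded total price, compute the earliest finishing time of a run by dynamic programming. Rounding changes the price of a run by at most $\eps y^*$, so this gives the required accuracy.

The solution assigns weights $x_{j,I}$ to execution intervals $I$ of jobs $j$. Each job has total weight at most $1$, and each point in time is covered by weight at most $m$. Independently, each job $j$ picks interval $I$ with probability $(1-\eps)x_{j,I}$, and otherwise picks nothing. Keep a picked interval unless its starting point lies in at least $m$ other picked intervals.

The number of those other intervals is a sum of independent indicators, with mean at most $(1-\eps)m$ and variance at most $m$. By Chebyshev's inequality, a picked interval is rejected with probability at most $1/(\eps^2m)\le\eps$. No point lies in $m+1$ kept intervals, since the one starting last would have been rejected. So the kept intervals fit on $m$ machines, and their expected number is at least $(1-O(\eps))\opt$.

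The distribution of a sum of independent indicators can be computed exactly in polynomial time. The method of conditional expectations therefore makes the rounding deterministic. This completes the proof of Theorem~\ref{thm:alg}.

\end{document}
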